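\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\no}{\par\medskip\noindent\refstepcounter{para}\thepara\ }
\newenvironment{stm}[1]{\noindent\textsc{#1:} \itshape}{\par\smallskip}
\newenvironment{prf}{\noindent\textsc{Proof:} }{\mbox{}\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

\begin{document}

\title{Finite index inclusions preserve $\Z$-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L35, 46L37, 46L55}
\keywords{Jiang--Su algebra, finite index, fusion category, order zero map}

\begin{abstract}
If two separable $C^*$-algebras are related by a conditional expectation of finite index, then one of them absorbs the Jiang--Su algebra $\Z$ exactly when the other does. Moreover, every action of a unitary fusion category on a separable $\Z$-stable $C^*$-algebra is equivariantly $\Z$-stable.
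\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\noindent
An inclusion $A\subset B$ of $C^*$-algebras has \emph{finite index} if there are a conditional expectation $E:B\to A$ and $\lambda>0$ such that $E(b)\ge\lambda b$ for all $b\in B_+$. This is the condition of Pimsner and Popa \cite{PP}; it is weaker than that of Watatani \cite{Wat}. For $\mathrm{II}_1$ factors it was shown in \cite{PP} that the McDuff property passes up and down such inclusions. The $C^*$-algebraic counterpart of the McDuff property is tensorial absorption of the Jiang--Su algebra $\Z$ of \cite{JS}, the regularity hypothesis of Elliott's classification program. One would therefore like to know whether $\Z$-stability passes along finite index inclusions, or whether finite index constructions can lead out of the regular world.

So far, this has been known only under additional hypotheses. Izumi \cite{Izu} proved the corresponding statement for pure infiniteness of simple $C^*$-algebras, which covers the simple, nuclear, traceless case. Osaka and Teruya showed that $\Z$-stability descends along unital inclusions with the Rokhlin property \cite{OT1} and, for simple nuclear algebras, with the tracial Rokhlin property \cite{OT2}. For inclusions coming from group actions one can appeal to equivariant absorption theorems, see \cite{MS} and the recent preprints \cite{OAI2} and \cite{Gar}; we claim no priority in that case. The symmetries of a general inclusion form a tensor category rather than a group. Equivariant $\Z$-stability for such symmetries was introduced in \cite{EGJ}, and verified there for a class of actions on AF algebras.

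We settle the problem for all separable $C^*$-algebras: if $A\subset B$ has finite index, then $A$ is $\Z$-stable if and only if $B$ is (Theorem~\ref{main}). There are no assumptions of simplicity, nuclearity, unitality, finite depth or Rokhlin type. We also show that every action of a unitary fusion category on a separable $\Z$-stable $C^*$-algebra is equivariantly $\Z$-stable (Theorem~\ref{main2}). It follows that a finite depth inclusion absorbs $\Z$ as an inclusion as soon as one of its two algebras does. For infinite depth this last assertion is false, so in general the copies of $\Z$ absorbed by $A$ and by $B$ have to be different.

The method goes back to Winter's proof that strongly self-absorbing $C^*$-algebras are $\Z$-stable \cite{Win}. There, commuting copies of a single order zero map are merged into one whose complement is a high tensor power, and hence small in the Cuntz semigroup. In Section~\ref{s1} we run this argument without the approximately inner flip, assuming only that there are no characters. The resulting statement is not new: by \cite[Section~3]{KR} it amounts to the character criterion proposed by Kirchberg and Rørdam, which has recently been established in \cite{OAI1}. We give a proof so as not to depend on that preprint. It then remains to rule out characters on certain central sequence algebras, and these have finite index in algebras containing $\Z$. This by itself is not enough, as the index two inclusion $\mathbb{C}\oplus\mathcal{B}(\ell^2)\subset\mathcal{B}(\mathbb{C}\oplus\ell^2)$ shows. The new ingredient is Lemma~\ref{kernel}: under a finite index condition, the kernel of an irreducible representation already determines whether it contains a given character of the subalgebra.

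\section{Tensor powers without a flip}\label{s1}

\noindent
In this section $D$ is a nonzero unital $C^*$-algebra, tensor products are maximal, and $[a]$ denotes the Cuntz class of $a$. We first produce two full orthogonal elements in a tensor power of $D$ (a splitting property considered in \cite{KR}), and then amplify as in \cite{Win}.

\no\label{gauss}
\begin{stm}{Lemma}
Let $n\ge1$ and $0\le r<1$.

Then there are $m\ge1$ and $g\in(\mathbb{R}^n)^{\otimes m}$ with the following property. Whenever $p_j^+,p_j^-\in\mathbb{R}^n$, $j=1,\ldots,m$, are unit vectors with $|\langle p_j^+,p_j^-\rangle|\le r$, the numbers
\[
\langle g,\,p_1^{\sigma_1}\otimes\ldots\otimes p_m^{\sigma_m}\rangle,\qquad\sigma\in\{+,-\}^m,
\]
include a strictly positive and a strictly negative one.
\end{stm}

\begin{prf}
Set $\kappa:=(1+r)/2<1$. For a system $p$ as in the statement, write $p_\sigma$ for the elementary tensors above, and put
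\[
G_p(g):=2^{-m}\sum_\sigma\max\{\langle g,p_\sigma\rangle,0\}.
\]
The average of the rank one projections onto $p_j^+$ and $p_j^-$ has norm at most $\kappa$. The average of the projections onto the $p_\sigma$ is the tensor product of these operators, so it has norm at most $\kappa^m$. By the Cauchy--Schwarz inequality, $G_p$ is Lipschitz with constant $\kappa^{m/2}$.

Let $g$ be a standard Gaussian vector. Then $G_p(g)$ has expectation $(2\pi)^{-1/2}>3/8$. An $L$-Lipschitz function of $g$ falls short of its expectation by $t$ or more with probability at most $\exp(-t^2/2L^2)$, see \cite[Theorem~5.6]{BLM}. Hence
\[
\mathbb{P}\big(G_p(g)\le1/4\big)\le\exp(-\kappa^{-m}/128),
\]
and likewise for $-g$.

Put $\delta:=(16\,m\,n^{m/2})^{-1}$. The set of admissible pairs $(p^+,p^-)$ contains a $\delta$-net, for the maximum of the two norms, with at most $(3/\delta)^{2n}$ elements. There are at most $(3/\delta)^{2nm}=\exp(O(m^2))$ systems built from this net. Moreover, $\|g\|\le2n^{m/2}$ with probability at least $3/4$. So for large $m$ there is $g$ with $\|g\|\le2n^{m/2}$ and $G_{p'}(\pm g)>1/4$ for all systems $p'$ built from the net. Given any system $p$, there is such a $p'$ with $\|p_\sigma-p'_\sigma\|\le m\delta$ for all $\sigma$, and then
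\[
G_p(\pm g)>1/4-2n^{m/2}m\delta=1/8>0.
\]
\end{prf}

\no\label{split}
If $D$ has no characters, then its commutators generate $D$ as a closed ideal, and hence as an algebraic ideal. We can thus write
\begin{equation}\label{comm}
\be_D=\sum_{i=1}^{k}r_i\,(y_{2i-1}y_{2i}-y_{2i}y_{2i-1})\,s_i
\end{equation}
with $r_i,s_i\in D$ and self-adjoint contractions $y_1,\ldots,y_{2k}\in D$. In particular, $D$ has a separable unital subalgebra without characters.

\smallskip
\begin{stm}{Proposition}
If $D$ has no characters, then some $D^{\otimes m}$ contains two orthogonal full positive elements.
\end{stm}

\begin{prf}
By \eqref{comm} there is $c>0$ such that, in every nonzero quotient of $D$, one of the $y_i$ has spectrum of diameter at least $c$. Set $y_0:=\be_D$ and $n:=2k+1$. The pairs of vectors in $\{1\}\times[-1,1]^{2k}$ at distance at least $c$ form a compact set, and each such pair is linearly independent. Hence there is $r<1$ bounding the absolute values of their normalized inner products. Take $m$ and $g$ from Lemma~\ref{gauss}, and define the self-adjoint element
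\[
h:=\sum_{i_1,\ldots,i_m=0}^{2k}g_{i_1\ldots i_m}\,y_{i_1}\otimes\ldots\otimes y_{i_m}\in D^{\otimes m}.
\]

Let $\pi$ be an irreducible representation of $D^{\otimes m}$, with restrictions $\pi_1,\ldots,\pi_m$ to the tensor factors. Each $\pi_j(D)''$ is a factor. For a factor $N$ the multiplication map is injective on the algebraic tensor product $N\odot N'$, and every $C^*$-norm on a tensor product dominates the spatial one \cite[Section~IV.4]{Tak}. By induction, any product of states on $\pi_1(D),\ldots,\pi_m(D)$ therefore defines a state on $\pi(D^{\otimes m})$.

Choose states $\rho_j^\pm$ on $\pi_j(D)$ such that the vectors $v_j^\pm:=(\rho_j^\pm(\pi_j(y_i)))_{i=0}^{2k}$ are at distance at least $c$. Then
\[
(\rho_1^{\sigma_1}\otimes\ldots\otimes\rho_m^{\sigma_m})(\pi(h))=\langle g,\,v_1^{\sigma_1}\otimes\ldots\otimes v_m^{\sigma_m}\rangle
\]
takes both signs as $\sigma$ varies. Thus $\pi(h_+)\ne0\ne\pi(h_-)$. As $\pi$ was arbitrary, $h_+$ and $h_-$ are full.
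\end{prf}

\no\label{pigeon}
The next lemma takes the place of \cite[Lemma~1.3]{Win}. The pigeonhole principle does the work which is done there by the flip.

\smallskip
\begin{stm}{Lemma}
Let $a,b\in D_+$ be orthogonal, with $b$ full.

Then there are $n\ge1$ and $w\in D^{\otimes n}$ such that
\[
a^{\otimes n}w=0\quad\text{and}\quad a^{\otimes n}\le w^*w\le2^na^{\otimes n}.
\]
In particular, $w^2=0$ and $2\cdot[a^{\otimes n}]\le[\be_{D^{\otimes n}}]$.
\end{stm}

\begin{prf}
Write $\be_D=\sum_{r=1}^Ns_r^*bs_r$ and put $z_r:=b^{1/2}s_ra^{1/2}$, so that
\[
\sum_{r=1}^Nz_r^*z_r=a\quad\text{and}\quad a^{1/2}z_r=0.
\]
Let $n:=N^2$. For $S\subset\{1,\ldots,n\}$ with $1\le|S|\le N$, let $w_S$ be the elementary tensor with entry $z_{|S|}$ at the positions in $S$ and $a^{1/2}$ elsewhere. Then $a^{\otimes n}w_S=0$, $w_S^*w_S\le a^{\otimes n}$, and $w_S^*w_{S'}=0$ for $S\ne S'$. Hence $w:=\sum_Sw_S$ satisfies $a^{\otimes n}w=0$ and
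\[
w^*w=\sum_Sw_S^*w_S\le2^na^{\otimes n}.
\]
For $c:\{1,\ldots,n\}\to\{1,\ldots,N\}$ put $a_c:=\bigotimes_iz_{c(i)}^*z_{c(i)}$. Then $a^{\otimes n}$ is the sum of all the $a_c$, while $w_S^*w_S$ is the sum of those $a_c$ for which $c$ is identically $|S|$ on $S$. Any $c$ takes some value $r$ at least $N\ge r$ times, so $a_c$ occurs in some $w_S^*w_S$. This gives $w^*w\ge a^{\otimes n}$.

Finally, $(w^2)^*w^2\le2^nw^*a^{\otimes n}w=0$, and $ww^*$ is both orthogonal and Cuntz equivalent to $a^{\otimes n}$.
\end{prf}

\no\label{quoted}
We shall use the following three results, in which $Z_{2,3}$ is the dimension drop algebra.
\begin{enumerate}
\item[(a)] \cite[Lemma~2.3]{Win} Let $\varphi_1,\ldots,\varphi_l:M_2\to D$ be c.p.c.\ order zero maps with pairwise commuting ranges and $\sum_i\varphi_i(\be)\le\be_D$, and let $d\in D_+$ satisfy $\varphi_1(e_{11})d=d$. Then there is a c.p.c.\ order zero map $\Phi:M_2\to D$ with $\Phi(\be)=\sum_i\varphi_i(\be)$ and $\Phi(e_{11})d=d$.
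\item[(b)] \cite[Proposition~5.1]{RW} If $\Phi:M_2\to D$ is c.p.c.\ order zero and $[\be_D-\Phi(\be)]\le[(\Phi(e_{11})-\varepsilon)_+]$ for some $\varepsilon>0$, then there is a unital $*$-homomorphism $Z_{2,3}\to D$.
\item[(c)] \cite[Theorem~1.1]{DT} The Jiang--Su algebra embeds unitally into $Z_{2,3}^{\otimes\infty}$.
\end{enumerate}

\no\label{amplify}
\begin{stm}{Proposition}
If $D$ has no characters, then there is a unital $*$-homomorphism from $Z_{2,3}$ to some finite tensor power of $D$.
\end{stm}

\begin{prf}
We are free to replace $D$ by a tensor power. Tensor powers of full elements are full, so by Proposition~\ref{split} and Lemma~\ref{pigeon} we may assume that $D$ contains a full contraction $w$ with $w^2=0$. There is then a c.p.c.\ order zero map $M_2\to D$ with $e_{21}\mapsto w$ and $e_{11}\mapsto|w|$. Since $D$ is unital, $d:=(|w|-\varepsilon)_+$ is full for some $\varepsilon>0$. Applying the function $t\mapsto\min\{t/\varepsilon,1\}$ to our map, we get a c.p.c.\ order zero map $\varphi:M_2\to D$ with $\varphi(e_{11})d=d$.

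The element $f:=\be_D-\varphi(\be)$ is orthogonal to $d$. Lemma~\ref{pigeon} gives $n$ with $2\cdot[f^{\otimes n}]\le[\be]$, whence $2^k\cdot[f^{\otimes nk}]\le[\be]$ for all $k$. Choose $k$ with $[\be_D]\le2^k\cdot[d]$ and set $l:=nk+1$. Then
\begin{equation}\label{small}
[f^{\otimes l}]\le2^k\cdot[d\otimes f^{\otimes nk}]\le[d\otimes\be^{\otimes(l-1)}].
\end{equation}
As in \cite[Proposition~2.4]{Win}, consider the order zero maps
\[
\varphi_i:=f^{\otimes(i-1)}\otimes\varphi\otimes\be^{\otimes(l-i)}:M_2\to D^{\otimes l},\qquad i=1,\ldots,l.
\]
Their ranges commute, because $f$ commutes with $\varphi(M_2)$, and $\sum_i\varphi_i(\be)=\be-f^{\otimes l}$. By \ref{quoted}(a) there is a c.p.c.\ order zero map $\Phi:M_2\to D^{\otimes l}$ such that $\be-\Phi(\be)=f^{\otimes l}$ and such that $\Phi(e_{11})$ acts as a unit on $d\otimes\be^{\otimes(l-1)}$. From \eqref{small} we get
\[
[\be-\Phi(\be)]\le[(\Phi(e_{11})-1/2)_+],
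\]
and \ref{quoted}(b) applies.
\end{prf}

\section{Dominating maps and characters}

\noindent
Here we show that a finite index condition, together with $\Z$-stability of the larger algebra, excludes characters on the smaller one. In order to go up an inclusion as well as down, we need maps somewhat more general than conditional expectations.

\no\label{dom}
Let $P$ and $Q$ be $C^*$-subalgebras of some $C^*$-algebra, with $QP\subset P$. Then $P$ is an ideal in the $C^*$-algebra $P+Q$. We call a linear map $T:P\to Q$ \emph{dominating} if it is a $Q$-bimodule map and
\[
P\to P+Q,\qquad x\mapsto T(x)-x,
\]
is completely positive. Such a map is itself completely positive, hence bounded.

A nondegenerate representation $\pi$ of $P$ on $H$ extends uniquely to $P+Q$; we denote the extension by $\pi$ as well. If there is a dominating map, then $\pi|_Q$ is nondegenerate, since $x^*x\le T(x^*x)\in Q$ for $x\in P$. For a character $\chi$ of $Q$ we set
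\[
H_\chi:=\{\xi\in H\mid\pi(q)\xi=\chi(q)\xi\text{ for all }q\in Q\}=(\pi(\ker\chi)H)^\perp,
\]
and we say that $\pi$ \emph{contains} $\chi$ if $H_\chi\ne0$.

\no\label{kernel}
\begin{stm}{Lemma}
Let $T:P\to Q$ be dominating and let $\chi$ be a character of $Q$. Let $\pi$ and $\pi'$ be irreducible representations of $P$ with the same kernel.

Then $\pi$ contains $\chi$ if and only if $\pi'$ does.
\end{stm}

\begin{prf}
Let $X$ be $P$, regarded as a right Hilbert $Q$-module with $\langle x,y\rangle:=T(x^*y)$. It is complete, as $\|x\|^2\le\|T(x^*x)\|\le\|T\|\,\|x\|^2$, and $P$ acts on it adjointably from the left. Let $\pi$ act on $H$. For $x_1,\ldots,x_k\in P$ we have $(x_i^*x_j)_{i,j}\le(T(x_i^*x_j))_{i,j}$, so there is a contraction
\[
\mu:X\otimes_QH\to H,\qquad x\otimes\xi\mapsto\pi(x)\xi.
\]
It intertwines the left actions of $P$. Write $L_x\xi:=x\otimes\xi$ and $\theta_{x,y}:=x\langle y,\,\cdot\,\rangle\in\cK(X)$. Then $\mu L_x=\pi(x)$ and $\theta_{x,y}\otimes\be=L_xL_y^*$, whence
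\begin{equation}\label{dual}
\mu(\theta_{x,y}\otimes\be)\mu^*=\pi(xy^*).
\end{equation}

For a closed ideal $J$ of $Q$, let $p_J$ be the projection of $X\otimes_QH$ onto the closed span of the vectors $x\otimes\xi$ with $x\in\overline{XJ}$ and $\xi\in H$. This subspace is $P$-invariant, so $\mu p_J\mu^*$ commutes with $\pi(P)$. By irreducibility,
\[
\mu p_J\mu^*=\nu_J(\pi)\cdot\be_H
\]
for a number $\nu_J(\pi)\ge0$. We claim that
\begin{equation}\label{nu}
\nu_J(\pi)=\sup\Big\{\Big\|\pi\Big(\sum_ix_ix_i^*\Big)\Big\|\;\Big|\;x_1,\ldots,x_k\in\overline{XJ},\ \Big\|\sum_i\theta_{x_i,x_i}\Big\|\le1\Big\}.
\end{equation}
Indeed, any such $u=\sum_i\theta_{x_i,x_i}$ satisfies $u\otimes\be\le p_J$. On the other hand, $\cK(\overline{XJ})$ has an approximate unit consisting of such elements, and along it $u\otimes\be\to p_J$ strongly. So \eqref{nu} follows from \eqref{dual}. It shows that $\nu_J(\pi)$ depends only on $\ker\pi$.

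Now let $I:=\ker\chi$. We have $p_Q=\be$, and $H=\overline{\pi(I)H}\oplus H_\chi$ as representations of $Q$. Hence $p_Q-p_I$ is the projection onto $X\otimes_QH_\chi$. Therefore $\nu_Q(\pi)>\nu_I(\pi)$ if and only if $\mu$ does not vanish on $X\otimes_QH_\chi$. This means that $\pi(P)H_\chi\ne0$, that is, $H_\chi\ne0$. The same holds for $\pi'$, with the same two numbers.
\end{prf}

\no\label{nochar}
Among separable $C^*$-algebras, $\Z$-stability passes to quotients, to inductive limits and to stably isomorphic algebras \cite[Section~3]{TW}. A $C^*$-algebra is \emph{separably $\Z$-stable} if each of its separable subsets lies in a separable $\Z$-stable subalgebra. This property also passes to quotients.

\smallskip
\begin{stm}{Proposition}
Let $T:P\to Q$ be dominating, with $P$ separably $\Z$-stable.

Then $\chi\circ T=0$ for every character $\chi$ of $Q$.
\end{stm}

\begin{prf}
Suppose that $\chi(T(x_0))\ne0$ for some $x_0\in P$. Choose inductively separable $\Z$-stable subalgebras $P_n\subset P$ such that $x_0\in P_1$ and, with $Q_n:=C^*(T(P_n))$,
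\[
P_n\cup Q_nP_n\subset P_{n+1}.
\]
Replacing $P$ and $Q$ by the closures of $\bigcup_nP_n$ and $\bigcup_nQ_n$, we may assume that $P$ is separable and $\Z$-stable.

The positive functional $\rho:=\chi\circ T$ is nonzero and vanishes on the closed left ideal $L$ of $P$ spanned by $P\cdot\ker\chi$. Hence $L\ne P$, and some pure state of $P$ vanishes on $L$. Let $\pi$ be its GNS representation, with cyclic vector $\xi$. Then $\pi(P)\pi(\ker\chi)\xi=0$, so $\pi(\ker\chi)\xi=0$. Thus $\pi$ contains $\chi$.

Next, let $\pi'$ be any irreducible representation containing $\chi$, and let $\xi'$ be a corresponding unit eigenvector. For $x\in P_+$ we have
\[
\langle\xi',\pi'(x)\xi'\rangle\le\langle\xi',\pi'(T(x))\xi'\rangle=\rho(x).
\]
So $\pi'$ is equivalent to a subrepresentation of the GNS representation of $\rho$. The latter acts on a separable Hilbert space, and inequivalent irreducible subrepresentations are orthogonal. Hence there are only countably many such $\pi'$, up to equivalence.

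However, $\pi(P)\cong\pi(P)\otimes\Z$. As $\Z$ is simple, each irreducible representation $\sigma$ of $\Z$ yields a faithful irreducible representation $\id\otimes\sigma$ of $\pi(P)\otimes\Z$, and inequivalent $\sigma$ yield inequivalent ones. Since $\Z$ is separable and not of type I, it has uncountably many inequivalent irreducible representations \cite{Gli}. We obtain uncountably many inequivalent irreducible representations of $P$ with the same kernel as $\pi$. By Lemma~\ref{kernel} they all contain $\chi$, a contradiction.
\end{prf}

\section{Central sequences}

\noindent
We now put the two preceding sections into a form that applies to central sequence algebras, and we construct the dominating map associated with a fusion category. We refer to \cite{Kir} for central sequences and to \cite[Chapter~2]{NT} for $C^*$-tensor categories.

\no\label{reindex}
Write $C_\infty:=\prod_{\mathbb N}C/\bigoplus_{\mathbb N}C$. For a nonzero separable $C^*$-algebra $A$ with multiplier algebra $\cM(A)$, put
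\[
F(A):=(\cM(A)_\infty\cap A')/\{x\mid xA=0\}.
\]
Multiplying by an approximate unit, one sees that $A_\infty\cap A'\to F(A)$ is surjective. The algebra $A$ is $\Z$-stable if and only if there is a unital $*$-homomorphism $\Z\to F(A)$; see \cite[Section~2]{TW} or \cite[Section~4]{Kir}. Each strictly increasing $\eta:\mathbb N\to\mathbb N$ induces a unital endomorphism $\eta^*$ of $F(A)$ via $(x_n)_n\mapsto(x_{\eta(n)})_n$.

\smallskip
\begin{stm}{Proposition}
Let $Q\subset F(A)$ be a unital $C^*$-subalgebra which is invariant under all $\eta^*$ and has no characters.

Then there is a unital $*$-homomorphism $\Z\to Q$.
\end{stm}

\begin{prf}
If $D,S\subset Q$ are separable, then $\eta^*(D)$ commutes with $S$ for a suitable $\eta$, cf.\ \cite[Proposition~1.12]{Kir}. Indeed, represent countable dense subsets of $D$ and $S$ by sequences $x^{(i)}$ and $s^{(j)}$ in $A$, and choose $\eta(n)$ so large that $\|[x^{(i)}_{\eta(n)},s^{(j)}_n]\|<1/n$ for $i,j\le n$. Consequently, every separable unital subalgebra $D\subset Q$ admits a sequence of unital $*$-homomorphisms into $Q$ with pairwise commuting ranges.

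By \ref{split} we may take $D$ without characters, and Proposition~\ref{amplify} yields a unital $*$-homomorphism $Z_{2,3}\to Q$. Commuting copies of its image give a unital $*$-homomorphism $Z_{2,3}^{\otimes\infty}\to Q$. Now use \ref{quoted}(c).
\end{prf}

\no\label{relcomm}
\begin{stm}{Lemma}
Let $C$ be separable and $\Z$-stable, and let $A\subset\cM(C)$ be a separable $C^*$-subalgebra.

Then $C_\infty\cap A'$ is separably $\Z$-stable. In particular, so is $F(C)$.
\end{stm}

\begin{prf}
As $C\cong C\otimes\Z^{\otimes\infty}$, there is a sequence of unital $*$-homomorphisms $\Z\to\cM(C)$ whose ranges asymptotically commute with $C$. Let $P_0\subset C_\infty\cap A'$ be a separable subalgebra. Passing to a subsequence, we get a unital $*$-homomorphism $\iota:\Z\to\cM(C)_\infty$ whose range commutes with the separable subsets $P_0$ and $AP_0$ of $C_\infty$. For $a\in A$, $x\in P_0$ and $z\in\Z$ we have
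\[
a\,\iota(z)x=ax\,\iota(z)=\iota(z)\,ax=\iota(z)x\,a.
\]
So the closed span of $\iota(\Z)P_0$ lies in $C_\infty\cap A'$. It contains $P_0$, and it is $\Z$-stable as a quotient of $P_0\otimes\Z$.
\end{prf}

\no\label{descent}
\begin{stm}{Proposition}
Let $C$ be separable and $\Z$-stable, let $A\subset\cM(C)$ be a separable $C^*$-subalgebra, and let $T:C\to A$ be dominating. Suppose that for every positive contraction $a\in A$ there is a positive contraction $c\in C$ with $T(c)\ge a$.

Then $A$ is $\Z$-stable.
\end{stm}

\begin{prf}
We may assume $A\neq0$. Inside $\cM(C)_\infty$, put $P:=C_\infty\cap A'$ and $Q:=A_\infty\cap A'$; then $QP\subset P$. Applying $T$ termwise, we get a dominating map $T_\infty:P\to Q$.

A sequential approximate unit of $C$ which is quasicentral for $A$ defines a positive contraction $e\in P$ with $ec=c$ for all $c\in C$. Hence $e\ge c$ for all positive contractions $c\in C$, and $t:=T_\infty(e)$ majorizes every positive contraction in $A$. Using an approximate unit of $A$, we find that $b^*(t-\be)b\ge0$ for all $b\in A$. The negative part $y$ of $t-\be\in\cM(A)_\infty\cap A'$ therefore satisfies
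\[
0\le y\,b^*(t-\be)b\,y=-b^*y^3b,
\]
so that $yA=0$. This shows that the image of $t$ in $F(A)$ is at least $\be$.

A character of $F(A)$ would thus pull back to a character $\chi$ of $Q$ with $\chi(T_\infty(e))\ge1$. This is impossible by Lemma~\ref{relcomm} and Proposition~\ref{nochar}. So $F(A)$ has no characters, and Proposition~\ref{reindex} applies.
\end{prf}

\no\label{fusion}
Let $\cC$ be a unitary fusion category. An \emph{action} of $\cC$ on $A$ is a unitary tensor functor from $\cC$ to the category of nondegenerate $A$--$A$ correspondences with adjointable bimodule maps. We use the same symbols for objects and morphisms of $\cC$ as for their images, and we suppress the coherent unitaries identifying tensor products; the tensor unit is $A$. For separable $A\ne0$, let
\[
F(A)^{\cC}:=\{(x_n)_n\in F(A)\mid\|x_n\xi-\xi x_n\|\to0\text{ for all }X\in\cC\text{ and }\xi\in X\}.
\]
The averaging map constructed below is modelled on Ocneanu's analysis of central sequences in finite depth subfactors, cf.\ \cite{EK}.

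\smallskip
\begin{stm}{Lemma}
Let $\cC$ act on a nonzero separable $C^*$-algebra $A$.

Then $F(A)^{\cC}$ is a unital $C^*$-subalgebra of $F(A)$, and there is a dominating map $T:F(A)\to F(A)^{\cC}$.
\end{stm}

\begin{prf}
For $X\in\cC$, let $R_X:A\to\bar X\otimes X$ and $\bar R_X:A\to X\otimes\bar X$ be a standard solution of the conjugate equations, so that $R_X^*R_X=d(X)$ is the dimension of $X$. For $\xi\in X$ and any $Y$, let $L_\xi:Y\to X\otimes Y$ be the map $\eta\mapsto\xi\otimes\eta$.

We first recall from \cite{KPW} why $A$ acts on $X$ by compact operators. The conjugate equations give $a\zeta=(\be_X\otimes R_X^*)(\bar R_X(a)\otimes\zeta)$ for $a\in A$ and $\zeta\in X$. If we replace $\bar R_X(a)$ by an elementary tensor $\xi\otimes\eta$, we obtain the operator $L_\xi R_X^*L_\eta$, and this is compact because $L_\xi:A\to X$ is. It follows that $\cK(X)$ is $\sigma$-unital. Hence $X$ has a frame, that is, a sequence $(\xi_i)_i$ with $\sum_i\theta_{\xi_i,\xi_i}=\be_X$ strictly.

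For $X,Y\in\cC$, consider the bounded sequences $t=(t_n)_n$ of adjointable right module maps $X\to Y$ such that $\|t_na-at_n\|\to0$ for all $a\in A$. Let $\cE(X,Y)$ be their quotient by the sequences with $\|t_na\|\to0$ for all $a\in A$. These spaces form a $C^*$-category with $\cE(A,A)=F(A)$, in which the morphisms of $\cC$ appear as constant sequences. For $V\in\cC$ we have a $*$-functor $t\mapsto t\otimes\be_V:=(t_n\otimes\be_V)_n$.

We claim that for $t\in\cE(X,Y)$ there is also a unique $\be_V\otimes t\in\cE(V\otimes X,V\otimes Y)$ such that
\begin{equation}\label{left}
\|(\be_V\otimes t)_nL_\zeta-L_\zeta t_n\|\to0\quad\text{for all }\zeta\in V.
\end{equation}
This condition is independent of representatives, since $V=AVA$. Uniqueness holds because $L_\zeta L_{\zeta'}^*=\theta_{\zeta,\zeta'}\otimes\be$ and $A$ acts on $V$ by compact operators. For existence, take a frame $(\zeta_i)_i$ of $V$ and set
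\[
s_n:=\sum_{i\le n}L_{\zeta_i}t_nL_{\zeta_i}^*,\qquad\text{so that}\qquad s_nL_\zeta=\sum_{i\le n}L_{\zeta_i}t_n\langle\zeta_i,\zeta\rangle.
\]
We have $\|s_n\|\le\|t_n\|$. In the second sum, the terms with $i>k$ contribute at most $\|t_n\|\,\|\sum_{i>k}\langle\zeta,\zeta_i\rangle\langle\zeta_i,\zeta\rangle\|^{1/2}$ in norm, which is small for large $k$. In the first $k$ terms, $t_n$ asymptotically commutes with $\langle\zeta_i,\zeta\rangle$. This proves \eqref{left} for $(s_n)_n$, and in the same way for $(s_n^*)_n$ and $t^*$. Combining the two, we see that $(s_n)_n$ asymptotically intertwines the actions of $\cK(V)\otimes\be$, hence those of $A$. The claim follows.

By \eqref{left} and uniqueness, $t\mapsto\be_V\otimes t$ is a $*$-functor which extends the usual one on $\cC$, and
\[
\be_W\otimes(\be_V\otimes t)=\be_{W\otimes V}\otimes t,\qquad(\be_V\otimes t)\otimes\be_W=\be_V\otimes(t\otimes\be_W).
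\]
For a morphism $v:V\to W$ of $\cC$ we moreover have
\begin{equation}\label{nat}
\begin{aligned}
(v\otimes\be_Y)(\be_V\otimes t)&=(\be_W\otimes t)(v\otimes\be_X),\\
(\be_Y\otimes v)(t\otimes\be_V)&=(t\otimes\be_W)(\be_X\otimes v).
\end{aligned}
\end{equation}
The first identity follows from $(v\otimes\be)L_\zeta=L_{v\zeta}$, and the second holds termwise. By \eqref{left}, an element $x\in F(A)$ lies in $F(A)^{\cC}$ if and only if $x\otimes\be_Y=\be_Y\otimes x$ for all $Y$. Thus $F(A)^{\cC}$ is a unital $C^*$-subalgebra. By \eqref{nat}, it suffices to test simple objects $Y$.

In what follows, $V$, $W$ and $X$ run through a finite set of representatives of the simple objects, including the tensor unit. For $x\in F(A)$, define
\[
T(x):=\sum_Xd(X)\,R_X^*(\be_{\bar X}\otimes x\otimes\be_X)R_X\in F(A).
\]
Every summand is completely positive in $x$, and the tensor unit contributes $x$ itself. So $T-\id$ is completely positive. For $q\in F(A)^{\cC}$ we have
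\[
(\be_{\bar X}\otimes q\otimes\be_X)R_X=(q\otimes\be_{\bar X\otimes X})R_X=R_Xq,
\]
so $T$ is an $F(A)^{\cC}$-bimodule map. It remains to show that $T(x)\in F(A)^{\cC}$.

For simple $Y$ and arbitrary $U$, let $\mathcal{B}(Y,U)$ be a basis of $\cC(Y,U)$ consisting of isometries with orthogonal ranges. Fix a simple $Y$. Decomposing $X\otimes Y$ and using \eqref{nat}, we get
\[
T(x)\otimes\be_Y=\sum_{X,V}\ \sum_{v\in\mathcal{B}(V,X\otimes Y)}d(X)\,u_v^*(\be_{\bar X}\otimes x\otimes\be_V)u_v,
\]
where $u_v:=(\be_{\bar X}\otimes v^*)(R_X\otimes\be_Y)$. By Frobenius reciprocity, the $u_v$ form a basis of $\cC(Y,\bar X\otimes V)$. The scalar endomorphism $u_v^*u_{v'}$ of $Y$ has the same categorical trace as $vv'^*$, so it equals $\delta_{v,v'}\,d(V)/d(Y)$. Therefore
\begin{equation}\label{slide}
T(x)\otimes\be_Y=\sum_{W,V}\frac{d(W)\,d(V)}{d(Y)}\sum_{u\in\mathcal{B}(Y,W\otimes V)}u^*(\be_W\otimes x\otimes\be_V)u,
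\end{equation}
an expression which does not depend on the choice of bases or representatives. Decomposing $Y\otimes\bar V$ instead, we get
\[
\be_Y\otimes T(x)=\sum_{V,W}\ \sum_{w\in\mathcal{B}(W,Y\otimes\bar V)}d(V)\,\tilde u_w^*(\be_W\otimes x\otimes\be_V)\tilde u_w,
\]
where $\tilde u_w:=(w^*\otimes\be_V)(\be_Y\otimes R_V)$. These form a basis of $\cC(Y,W\otimes V)$ with $\tilde u_w^*\tilde u_{w'}=\delta_{w,w'}\,d(W)/d(Y)$. Hence $\be_Y\otimes T(x)$ also equals the right hand side of \eqref{slide}.
\end{prf}

\section{$\Z$-stability}

\noindent
Both theorems now follow quickly. After proving them we record two corollaries, and an example marking the limits of the second theorem.

\no\label{main}
\begin{stm}{Theorem}
Let $A\subset B$ be a finite index inclusion of separable $C^*$-algebras.

Then $A$ is $\Z$-stable if and only if $B$ is $\Z$-stable.
\end{stm}

\begin{prf}
Let $E:B\to A$ be a conditional expectation such that $E-\lambda\cdot\id$ is positive for some $0<\lambda\le1$. By a theorem of Frank and Kirchberg \cite[Theorem~1]{FK}, this map becomes completely positive if we decrease $\lambda$ suitably, and we do so.

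If $B$ is $\Z$-stable, then Proposition~\ref{descent}, with $C:=B$ and $T:=\lambda^{-1}E$, shows that $A$ is $\Z$-stable.

Now suppose that $A$ is $\Z$-stable. Let $Y$ be $B$, regarded as a full Hilbert $A$-module with $\langle x,y\rangle:=E(x^*y)$, and put $C:=\cK(Y)$. This algebra is separable and Morita equivalent to $A$. So it is stably isomorphic to $A$ by \cite{BGR}, and hence $\Z$-stable. Left multiplication on $Y$ embeds $B$ into $\cM(C)$. We shall apply Proposition~\ref{descent} to the unnormalized dual expectation of \cite{Wat} and \cite{KPW}, which is obtained as follows.

Represent $B$ faithfully on a Hilbert space $H$. The multiplication map $\mu:Y\otimes_AH\to H$ has norm at most $\lambda^{-1/2}$. As in \eqref{dual}, the completely positive map $T:c\mapsto\mu(c\otimes\be)\mu^*$ on $C$ satisfies
\[
T(\theta_{x,y})=xy^*\quad\text{for }x,y\in Y.
\]
Hence $T$ takes values in $B$ and is a $B$-bimodule map.

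To see that $T$ is dominating, note that every positive element of $M_n(C)=\cK(Y^n)$ is a limit of sums of matrices $(\theta_{x_i,x_j})_{i,j}$. For $y_1,\ldots,y_n\in Y$ and $z:=\sum_jx_j^*y_j\in B$ we have
\[
\sum_{i,j}\langle y_i,\theta_{x_i,x_j}y_j\rangle=E(z)^*E(z)\le E(z^*z)=\sum_{i,j}\langle y_i,x_ix_j^*y_j\rangle.
\]
Thus $(\theta_{x_i,x_j})_{i,j}\le(T(\theta_{x_i,x_j}))_{i,j}$ in $M_n(\cM(C))$, as required.

Finally, if $b\in B$ is a positive contraction, then $c:=\theta_{b^{1/2},b^{1/2}}$ is positive, has norm $\|E(b)\|\le1$, and satisfies $T(c)=b$. By Proposition~\ref{descent}, with $B$ in place of $A$, the algebra $B$ is $\Z$-stable.
\end{prf}

\no\label{main2}
An action of $\cC$ on $A$ is \emph{equivariantly $\Z$-stable} if it is cocycle conjugate to its tensor product with the identity on $\Z$. For separable $A$, the main result of \cite{EGJ} says that this holds if and only if $\Z$ embeds unitally into $F(A)^{\cC}$.

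\smallskip
\begin{stm}{Theorem}
Let a unitary fusion category $\cC$ act on a nonzero separable $\Z$-stable $C^*$-algebra $A$.

Then $\Z$ embeds unitally into $F(A)^{\cC}$, so the action is equivariantly $\Z$-stable.
\end{stm}

\begin{prf}
By Lemma~\ref{relcomm}, $F(A)$ is separably $\Z$-stable. Lemma~\ref{fusion} provides a dominating map $T:F(A)\to F(A)^{\cC}$. Since $T(\be)\ge\be$, Proposition~\ref{nochar} shows that $F(A)^{\cC}$ has no characters. By its definition, $F(A)^{\cC}$ is invariant under passing to subsequences, so Proposition~\ref{reindex} applies.
\end{prf}

\no\label{depth}
Let $A\subset B$ be a unital inclusion of finite Watatani index, where $A$ has trivial centre. It has \emph{finite depth} if the unitary tensor category generated by the $A$--$A$ correspondence $B$ is a fusion category.

\smallskip
\begin{stm}{Corollary}
Let $A\subset B$ be a finite depth inclusion of separable $C^*$-algebras, one of which is $\Z$-stable.

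Then there is an isomorphism $B\to B\otimes\Z$ which maps $A$ onto $A\otimes\Z$.
\end{stm}

\begin{prf}
By Theorem~\ref{main}, $A$ is $\Z$-stable. The Hilbert module norm on $B$ is equivalent to the $C^*$-norm, so Theorem~\ref{main2} yields a unital $*$-homomorphism $\Z\to A_\infty\cap B'$. For unital inclusions of separable $C^*$-algebras, the existence of such a map implies the conclusion by \cite{Sar}.
\end{prf}

\no
\begin{stm}{Corollary}
Let $A\subset B$ be a finite index inclusion of simple, separable, unital, infinite dimensional $C^*$-algebras, one of which has finite nuclear dimension.

Then both have nuclear dimension at most one.
\end{stm}

\begin{prf}
For such algebras, finite nuclear dimension implies $\Z$-stability \cite{Win2}, while nuclearity and $\Z$-stability imply nuclear dimension at most one \cite{CETWW}. In view of Theorem~\ref{main}, it suffices to recall why $A$ and $B$ are both nuclear.

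Nuclearity passes from $B$ to $A$ because of $E$. If $A$ is nuclear, take $T:C\to B$ as in the proof of Theorem~\ref{main}; then $C^{**}$ is injective. The element $z:=T^{**}(\be)$ is central in $B^{**}$ and at least $\be$. So $z^{-1}T^{**}$ is a unital completely positive left inverse of the natural map $B^{**}\to C^{**}$. Hence $B^{**}$ is injective and $B$ is nuclear.
\end{prf}

\no
\textsc{Remark:}
Finite depth cannot simply be omitted from Corollary~\ref{depth}. The example is familiar from subfactor theory, cf.\ \cite{Bis}. Let $\alpha$ be the Bernoulli shift of the free group $\mathbb{F}_2=\langle s,t\rangle$ on $A:=\Z^{\otimes\mathbb{F}_2}\cong\Z$, and embed $A$ into $B:=M_3(A)$ by
\[
a\mapsto\mathrm{diag}(a,\alpha_s(a),\alpha_t(a)).
\]
This inclusion has finite Watatani index. A bounded sequence in $A$ which asymptotically commutes with $B$ is asymptotically $\alpha$-invariant. Since the Bernoulli shift has spectral gap, such a sequence is asymptotically scalar in the trace $2$-norm. Any limit trace is therefore a character of $A_\infty\cap B'$, and $\Z$ does not embed unitally into this algebra. Our argument leaves open the intermediate case of infinite depth inclusions with amenable standard invariant, where the sum defining $T$ in Lemma~\ref{fusion} diverges.

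\end{document}
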